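\documentclass[12pt]{article}
\usepackage{fullpage,mathtools,amssymb,amsthm,enumerate,algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Inf}{\mathsf{Inf}}

\title{\bf Oaxaca-Blinder Adjustment with Arbitrary Regression Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Imputing missing potential outcomes with a regression model gives valid randomization inference when the fit is stable and lies in a class of low entropy. We remove both conditions and determine what can be achieved without them. For any regression algorithm, averaging the imputation estimator over small training sets gives an unbiased, asymptotically linear estimator of the average treatment effect. We then find the minimax mean-squared error, with the sharp constant, as a function of the algorithm's learning curve. It can exceed the familiar residual-variance formula by any factor. Finally, we construct a confidence interval that is asymptotically valid for every algorithm and has the minimax length, without knowledge of the curve. It assumes only bounded fourth moments of the outcomes, but it is not computationally practical.
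\end{abstract}

\section{Introduction}

\subsection{Motivation}

We ask how much precision a completely randomized experiment can gain from a regression algorithm about which nothing is assumed. Our starting point is the work of Guo and Basse \cite{GB}, which extends Lin's \cite{Lin} analysis of least squares. They fit a model in each arm, impute the missing outcomes, and average the imputed effects.

\begin{theorem}\label{gb}
\textup{\textbf{(Guo and Basse, informal)}}\\
Suppose that the fit in each arm is prediction unbiased, approaches a nonrandom function (``stability''), and typically lies in a class with finite entropy integral. Under moment and nondegeneracy conditions, the imputation estimator is asymptotically linear and normal. A valid interval is $\hat\tau\pm z_{1-\alpha/2}(\widehat{\mathsf{MSE}}(1)/n_1+\widehat{\mathsf{MSE}}(0)/n_0)^{1/2}$.
\end{theorem}

They ask whether the entropy condition can be dropped, and they point out that stability is hard to verify for complex models. A complete answer should have three properties.
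\begin{enumerate}
\item \textit{No conditions on the algorithm}.\\ Coverage holds however erratic the fitted models are.
\item \textit{Validity from randomization}.\\ The units are fixed and the design is complete randomization.
\item \textit{Optimal length}.\\ No valid interval is shorter in the worst case, given how well the algorithm predicts.
\end{enumerate}

Existing methods have some of these properties. Sample splitting gives unbiased estimates for any algorithm \cite{AM,WG,SZ}. The conditional cross-fitting of Lu, Shi, Liu and Ding \cite{Lu} removes the entropy condition but keeps stability. Cohen and Fogarty \cite{CF} add a no-harm guarantee to Theorem \ref{gb}. Li and Zhao \cite{LZ} allow nonconvergent fits by training on past units only; their central limit theorem assumes that the conditional variance of the resulting martingale concentrates (their Condition 3). For i.i.d.\ data, Fava \cite{Fava} proves normality of cross-fitting under mean-square stability and a locality condition. Combining splits by Bonferroni or median rules \cite{CDDF} avoids stability but widens the interval. We know of no earlier result with property 3.

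This paper obtains all three. Theorem \ref{linear} proves the expansion of Theorem \ref{gb}, for a split-averaged estimator, without any of the three structural conditions. One might then hope that the variance formula of Theorem \ref{gb} is attainable for every algorithm, with out-of-sample errors in place of in-sample ones. Theorem \ref{minimax} shows that it is not, for any estimator, and gives the formula that replaces it. Theorem \ref{ci} attains that formula with a confidence interval.

\subsection{The potential outcomes model}

The population consists of $n$ fixed triples $(y_{1i},y_{0i},\mathbf{x}_i)$. The treated set $S_1$ is a uniformly random subset of size $n_1$, and its complement $S_0$ has size $n_0$. We see all covariates, and we see $y_{ti}$ for $i\in S_t$. The target is $\tau=\bar y_1-\bar y_0$, where $\bar y_t=\frac1n\sum_i y_{ti}$. We write $p_t=n_t/n$ and $\lambda_t=(1-p_t)/p_t$, and assume $p_0,p_1\ge p_{\min}>0$. Limits are taken along arbitrary sequences of populations and algorithms. We put $\|v\|_n^2=\frac1n\sum_iv_i^2$ and $(a)_K=a(a-1)\cdots(a-K+1)$.

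\section{Averaging Oaxaca-Blinder over splits}

\subsection{The estimator}

An \emph{algorithm} is any measurable rule that, given an arm $t$, a set $T$, the outcomes $(y_{ti})_{i\in T}$ and all covariates, returns predictions $f_{t,T}(1),\dots,f_{t,T}(n)$. For a randomized algorithm, we condition on its seed.

\begin{algorithm}[H]
\caption{Split-averaged imputation in arm $t$, with training size $0\le m<n_t$}\label{split}
\begin{algorithmic}[1]
\State Choose $T\subset S_t$ with $|T|=m$ and compute $f_{t,T}$.
\State Shift the predictions by the mean of $y_{ti}-f_{t,T}(i)$ over $S_t\setminus T$.
\State Impute the unobserved $y_{ti}$ by the shifted predictions, and average over all $n$ units.
\State \textbf{Return} the average $\hat Y_t(m)$ of this quantity over all choices of $T$.
\end{algorithmic}
\end{algorithm}

This is the subsampling Rao-Blackwell estimator of Sanguiao Sande and Zhang \cite{SZ}, who leave the efficient choice of subsampling scheme open. We allow mixtures of training sizes. For probability vectors $w_1$ and $w_0$, let
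\[
\hat\tau_w=\sum_m w_{1,m}\hat Y_1(m)-\sum_m w_{0,m}\hat Y_0(m).
\]

\subsection{The learning curve}

For $i\notin T$, let $e_{t,T}(i)$ be the residual $y_{ti}-f_{t,T}(i)$ minus its average over $T^c$.

\begin{definition}
\textup{\textbf{(Learning curve)}}\\
Let $T$ be a uniformly random set of size $m$, and let $I$ be uniform on $T^c$. The \underline{learning curve} is $R_t(m)=\E[e_{t,T}(I)^2]$, for $0\le m<n_t$.
\end{definition}

Thus $R_t(m)$ is at most the out-of-sample mean-squared error. With $c_m=1-m/n$, a single split in Algorithm \ref{split} has error $c_m$ times the mean of $e_{t,T}$ over $S_t\setminus T$. If $T$ holds the first $m$ units of arm $t$ in a random order and $I$ is the next one, then
\begin{equation}\label{error}
\hat Y_t(m)-\bar y_t=c_m\,\E[e_{t,T}(I)\mid S_t].
\end{equation}

\subsection{An illustration}

The following first-order calculation is for motivation only. Let $y_{0i}=0$. Let the units form groups of size $K$, identified by the covariate, with $y_{1i}$ constant in each group. Draw the group values independently from a normal law with variance $\sigma^2$ and unknown mean. An algorithm that copies a groupmate's outcome, when it can, has $R_1(m)\approx\sigma^2(1-m/n)^{K-1}$. Treating its final residuals as fixed suggests the variance $\sigma^2(1-p_1)^K/n_1$.

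But the experiment only reveals a random fraction $\pi=1-(1-p_1)^K$ of the groups. The posterior variance of $\tau$ is therefore about $K\sigma^2(1-\pi)/(n\pi)$, which is larger by the factor $Kp_1/\pi$. The algorithm errs rarely, but its errors come in clumps. The clumping shows up in the steepness of the learning curve.

\section{Theoretical results}

\subsection{Asymptotic linearity}

Fix $m$, and let $\epsilon^*_{ti}=\E[e_{t,T}(i)\mid i\notin T]$. These constants sum to zero. The instability of the algorithm is
\[
W_t=\E[(e_{t,T}(I)-\epsilon^*_{tI})^2]=R_t(m)-\|\epsilon_t^*\|_n^2 .
\]
Let $\hat R_t$ be the sample variance of the residuals on $S_t\setminus T$, averaged over $T$.

\begin{theorem}\label{linear}
\textup{\textbf{(Asymptotically linear expansion)}}\\
Let $c>0$ and $m\le(1-c)n_t$. For every algorithm and population,
\[
\hat Y_t(m)-\bar y_t=\frac1{n_t}\sum_{i\in S_t}\epsilon_{ti}^*+\mathsf{Rem}_t,\qquad
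\E[\mathsf{Rem}_t^2]\le C\Big(\frac{mW_t}{n^2}+\frac{R_t(m)}{n^3}\Big),
\]
where $C$ depends only on $c$ and $p_{\min}$. Suppose also that $m=o(n)$, that $\E[e_{t,T}(I)^4]=O(1)$ in both arms, and that $R_1(m)+R_0(m)$ is bounded away from zero. Then
\[
\hat Y_1(m)-\hat Y_0(m)\pm z_{1-\alpha/2}\sqrt{\hat R_1/n_1+\hat R_0/n_0}
\]
has asymptotic coverage at least $1-\alpha$.
\end{theorem}

When $R_t(m)$ is bounded, the remainder is $o_p(n^{-1/2})$ if either $W_t\to0$ or $m/n\to0$. The second case asks for no stability at all. That subsampling has a stabilizing effect is known \cite{Hoeffding,CSA,SBW}. The average over $T$ may be replaced by an average over $B\to\infty$ random splits, which adds only $O(1/(nB))$ to the variance. The cost of this simple method is that it trains on a vanishing fraction of the data. We turn to that cost next.

\subsection{The minimax variance}

Let $\bar k=\min(n_0,n_1)$. For $1\le K\le\bar k$ and a probability vector $b=(b_1,\dots,b_{\bar k})$, set
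\begin{equation}\label{Delta}
\Delta_{t,K}(m)=\frac{K(n+1-K)\,(m)_{K-1}\,(n-n_t)_K}{(n_t)_K\,(n-m)_{K+1}},\qquad \Delta_{t,b}=\sum_Kb_K\Delta_{t,K}.
\end{equation}
For nonnegative curves $r=(r_1,r_0)$, define
\[
s_n(r)=\max_b\sum_{t\in\{0,1\}}\ \min_{0\le m<n_t}c_m\sqrt{r_t(m)\Delta_{t,b}(m)} .
\]

\begin{theorem}\label{minimax}
\textup{\textbf{(Minimax variance)}}\\
Let $r$ be any pair of nonnegative curves.
\begin{enumerate}[(i)]
\item There are weights $w$, depending only on $r,n_0,n_1$, such that $\hat\tau_w$ is unbiased and $\Var(\hat\tau_w)\le s_n(r)^2$ for every algorithm and population with $R_t\le r_t$ in both arms.
\item There is an algorithm for which every estimator has worst-case mean-squared error at least $(1-\beta_n)s_n(r)^2$ over the populations with $R_t\le r_t$ in both arms. Here $\beta_n\to0$ depends only on $p_{\min}$.
\end{enumerate}
\end{theorem}

Part (i) holds for every $n$ and needs no moment conditions. In part (ii), the estimator may be biased and may know both $r$ and the algorithm. The hard instance is artificial: it stores side information in the trailing digits of the outcomes. As in the structure-agnostic bounds of \cite{BKW}, it describes what predictive accuracy alone can guarantee. Particular algorithms may do better.

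\subsection{Confidence intervals}

For large samples, we index training sizes by the odds ratio $u_t(m)=\lambda_tm/(n-m)\in[0,1)$. Conversely, let $\theta_t(u)=u/(u+\lambda_t)$ and $m_t(u)=\lfloor n\theta_t(u)\rfloor$. For curves $r_t$ on $[0,1]$, the counterpart of $\sqrt n\,s_n$ is
\begin{equation}\label{s}
s(r)=\sup_b\sum_{t\in\{0,1\}}\min_{0\le u\le1}\sqrt{\lambda_tr_t(u)q_b(u)},\qquad q_b(u)=\sum_{K\ge1}b_KKu^{K-1},
\end{equation}
where $b$ ranges over finitely supported probability vectors.

Theorem \ref{minimax} does not by itself give an interval. The optimal weights are unknown, and the error of $\hat\tau_w$ need not be normal: it can behave like a product of two normal variables. Algorithm \ref{interval} restores normality by convex aggregation \cite{Nem} of the fits from all nearby training sets. The aggregate's target can only improve when data are added, and this monotonicity drives the proof.

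The tuning parameter is an integer $L\ge2$. Write $y^L$ for $y$ clipped to $[-L,L]$, and set
\[
\mathcal U_L=\{l/2^L:0<l<2^L\},\qquad \eta=(\log n)^{-1/2},\qquad\delta=(\log n)^{-1/4}.
\]
For probability vectors $w_1,w_0$ on $\mathcal U_L$ and a nonnegative array $R$, let
\[
\sigma(w,R)=\sup_b\sum_{t,u}w_{t,u}\sqrt{\lambda_tR_{t,u}\,q_b(u)}.
\]

\begin{algorithm}[H]
\caption{An interval of minimax length}\label{interval}
\begin{algorithmic}[1]
\State Draw $n$ independent uniforms on $[0,1]$. Give the $n_1$ smallest to the treated units and the rest to the controls, in random order. Call these labels $U_{1i}$, and put $U_{0i}=1-U_{1i}$.
\State Let $S_t'=\{i:U_{ti}\le p_t-2\delta\}$ and $H_t=\{i:p_t-2\delta<U_{ti}\le p_t-\delta\}$. If $S'_t\cup H_t\not\subset S_t$ for some $t$, return $\{0\}$.
\For{$t\in\{0,1\}$ and $u\in\mathcal U_L$}
\State Draw $\theta$ uniformly from $[\theta_t(u)+\eta,\theta_t(u)+2\eta]$, and let $T=\{i:U_{ti}\le\theta\}$.
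\State For $T'\subset T$ of size $m_t(u)$ and $a\in\R$, form the vector equal to $y_t^L$ on $T'$ and to $(f_{t,T'}+a)^L$ elsewhere. Let $\mathcal C_T$ be the convex hull of these vectors.
\State Let $g\in\mathcal C_T$ minimize $\sum_{i\in H_t}(y^L_{ti}-g_i)^2$, with a fixed rule for ties. If $\mathcal C_T$ is empty, let $g=0$.
\State With $\zeta=(p_t-2\delta-\theta)/(1-\theta-\delta)$, compute
\[
\tilde Y=\frac1n\Big[\sum_{T\cup H_t}y^L_{ti}+\sum_{(T\cup H_t)^c}g_i+\frac1\zeta\sum_{S_t'\setminus T}(y^L_{ti}-g_i)\Big],\qquad
\tilde R=\frac{\sum_{S_t'\setminus T}(y^L_{ti}-g_i)^2}{n(p_t-2\delta-\theta)}.
\]
\State Average $\tilde Y$ and $\tilde R$ over $T$, given $(S_t',H_t,\theta)$, to get $\hat Y_{t,u}$ and $\hat R_{t,u}$.
\EndFor
\State Let $\hat w$ minimize $\sigma(w,\hat R+1/L)+|w|^2/L$, and put $\hat\sigma=\sigma(\hat w,\hat R+1/L)$.
\State Let $\hat\tau$ be $\sum_u(\hat w_{1,u}\hat Y_{1,u}-\hat w_{0,u}\hat Y_{0,u})$ plus the difference of arm means of $y-y^L$.
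\State \textbf{Return} $\hat\tau\pm z_{1-\alpha/2}\hat\sigma/\sqrt n$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{ci}
\textup{\textbf{(Confidence intervals of minimax length)}}\\
There is a sequence $L_n\to\infty$, depending only on $p_{\min}$ and $\alpha$, for which Algorithm \ref{interval} has the following properties. In (ii) and (iii), suppose that $p_1$ converges and that $r_0,r_1$ are continuous and positive on $[0,1]$. We write $\hat h$ for the half-length of an interval.
\begin{enumerate}[(i)]
\item If $\frac1n\sum_iy_{ti}^4=O(1)$ in both arms, then for every algorithm the asymptotic coverage is at least $1-\alpha$.
\item If $\limsup_nR_t(m_t(u))\le r_t(u)$ for each $t$ and $u\in(0,1)$, then
\[
\limsup_n\ n\E[\hat h^2]\le z_{1-\alpha/2}^2\,s(r)^2 .
\]
Here $R_t$ may be replaced by its minimum with the population variance of $y_t$.
\item This bound cannot be improved. There are algorithms and a constant $M$ with the following property. Let $\mathcal P_n$ consist of the populations with $\frac1n\sum_iy_{ti}^4\le M$ and $R_t(m)\le r_t(u_t(m))$ for all $t,m$. Any interval with asymptotic coverage at least $1-\alpha$ uniformly over $\mathcal P_n$ satisfies
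\[
\liminf_n\ \sup_{\mathcal P_n}\ n\E[\hat h^2]\ge z_{1-\alpha/2}^2\,s(r)^2 .
\]
\end{enumerate}
\end{theorem}

Algorithm \ref{interval} does not use $r$, so one procedure is optimal for all curves at once. It is, however, an existence result. It uses auxiliary randomness and exponentially many fits, and its tuning makes sense only for very large $n$.

\section{Examples}

\subsection{Flat learning curves}

Suppose that the prediction error has the same limit $r_t$ at every positive training fraction. Since $\min_uq_b(u)=b_1$, the supremum in (\ref{s}) is attained at $b_1=1$, and
\[
s(r)^2=\big(\sqrt{\lambda_1r_1}+\sqrt{\lambda_0r_0}\big)^2=\frac{r_1}{p_1}+\frac{r_0}{p_0}-\big(\sqrt{r_1}-\sqrt{r_0}\big)^2 .
\]
This is at most the variance formula of Theorem \ref{gb}, and the fitted models need not converge. Taking $r_t$ to be the limiting variance of $y_t$, we also see that Algorithm \ref{interval} is asymptotically no wider than Neyman's unadjusted interval, in mean square, whatever the algorithm.

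\subsection{Improving learning curves}\label{improving}

Since $\int_0^1q_b=1$, we have $\min_ur_t(u)q_b(u)\le(\int_0^1du/r_t(u))^{-1}$. Hence
\[
s(r)\le\sum_t\Big(\frac1{\lambda_t}\int_0^1\frac{du}{r_t(u)}\Big)^{-1/2}.
\]
So the harmonic mean of the curve can always be attained. Equality holds when $1/r_1$ and $1/r_0$ are multiples of one polynomial with nonnegative coefficients, as we may take $q_b$ proportional to that polynomial.

For instance, let $r_t(u)=1/(1+Au^k)$. Then $s(r)^2$ exceeds its value for the flat curve $r_t(1)$ by the factor $(1+A)/(1+A/(k+1))$, which tends to $k+1$ as $A\to\infty$. By Theorem \ref{minimax}(ii) and (\ref{limit}) below, there is no constant $C$ such that the mean-squared error $C\sum_tR_t(n_t-1)/n_t$ is attainable for every algorithm.

\section{Conclusion}

Stability and low entropy are not needed for randomization inference after covariate adjustment. Without them, the attainable precision depends on the whole learning curve, through $s_n(r)$. The variance bound, and validity with small training sets, are available from simple split averaging. We have not shown that the optimal interval can be computed from polynomially many fits, and we leave this open.

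\section{Appendix}
\subsection{Proofs}

\subsubsection{A covariance inequality}

We use the following standard fact (see \cite{Filmus}). The real functions on the $a$-subsets of an $n$-set form an orthogonal sum of pairwise nonisomorphic irreducible representations $V_0,\dots,V_{\min(a,n-a)}$ of the symmetric group. The space $V_K$ is spanned by the products $\prod_{l\le K}(z_{i_l}-z_{j_l})$ over $2K$ distinct indices, where $z$ is the indicator of the subset. By Schur's lemma, an operator that commutes with permutations acts as a scalar on each $V_K$.

Apply this to functions of the assignment, with $\langle g,g'\rangle=\E[gg']$. The spaces $V_0,\dots,V_{\bar k}$ are the same whether we describe the assignment by $S_1$ or by $S_0$. Let $\Pi_K$ be the projection on $V_K$, and let $d_K=\dim V_K$. List arm $t$ in random order, and let $T_m$ be its first $m$ units.

\begin{lemma}\label{spectral}
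Let $\gamma_{t,K}(m)=(m)_K(n-n_t)_K/[(n_t)_K(n-m)_K]$. For every function $g$ of the assignment and $0\le m\le n_t$,
\[
\E\big[\E[g\mid T_m]^2\big]=\sum_{K\ge0}\gamma_{t,K}(m)\|\Pi_Kg\|^2 .
\]
Moreover, $\gamma_{t,K}(m+1)-\gamma_{t,K}(m)=\Delta_{t,K}(m)$ for $K\ge1$ and $m<n_t$.
\end{lemma}

\begin{proof}
The quadratic form is permutation invariant, so it suffices to treat one product $g$ in each $V_K$. By symmetry, $\E[g\mid T_m]=0$ unless $T_m$ contains exactly one unit of each pair. In that case $g\ne0$ exactly when the other $K$ units avoid $S_t$. So $\E[g\mid T_m]$ is $(n-n_t)_K/(n-m)_K$ times the same product evaluated at $T_m$. On $a$-subsets, the product has mean square $2^K(a)_K(n-a)_K/(n)_{2K}$. This gives $\gamma_{t,K}(m)$. The last claim follows from $(m+1)(n-m)-(m+1-K)(n-m-K)=K(n+1-K)$.
\end{proof}

\begin{lemma}\label{cov}
\textup{\textbf{(Covariance inequality)}}\\
Let $T=T_m$, and let $I$ be the next unit. Let $a_T(i)$ be any array with $\sum_{i\notin T}a_T(i)=0$, and put $D=c_m\E[a_T(I)\mid S_t]$. Then $\E D=0$, and for every $g$,
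\[
|\langle D,g\rangle|\le c_m\Big(\E[a_T(I)^2]\sum_{K\ge1}\Delta_{t,K}(m)\|\Pi_Kg\|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $\E[a_T(I)\mid T]=0$ and $\E[g\mid T,I]=\E[g\mid T_{m+1}]$. Hence
\[
\langle D,g\rangle=c_m\E\big[a_T(I)\,(\E[g\mid T_{m+1}]-\E[g\mid T_m])\big].
\]
Apply the Cauchy-Schwarz inequality, and use Lemma \ref{spectral} for the martingale increment.
\end{proof}

\subsubsection{Proof of Theorem \ref{linear}}

\begin{proof}
Let $D$ be the error (\ref{error}), let $\Lambda=n_t^{-1}\sum_{S_t}\epsilon^*_{ti}\in V_1$, and let $z_i=\one\{i\in S_t\}$. Conditioning on $(T,I)$ gives
\[
\E[Dz_i]=\frac{c_m(n-n_t)}{n(n-m-1)}\,\epsilon^*_{ti},\qquad\text{while}\qquad\E[\Lambda z_i]=\frac{n-n_t}{n(n-1)}\,\epsilon^*_{ti}.
\]
So $\Pi_1D=(1+O(1/n))\Lambda$, and $\|\Pi_1D-\Lambda\|^2\le CR_t(m)/n^3$.

In Lemma \ref{cov}, the array obtained by centering $\epsilon_t^*$ on $T^c$ produces exactly $\Lambda$. So $D-\Lambda$ is produced by centering $e_{t,T}-\epsilon_t^*$, an array with mean square at most $W_t$. Taking $g=\sum_{K\ge2}\Pi_KD$ yields $\|g\|^2\le W_t\max_{K\ge2}\Delta_{t,K}(m)$. By (\ref{Delta}),
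\[
\Delta_{t,K}(m)\le\frac{Kn}{n_t(n-m)}\Big(\frac m{n_t-1}\Big)^{K-1},
\]
so the maximum is at most $Cm/n^2$. This proves the expansion.

Now let $m=o(n)$, and put $\Gamma_T=(n-m)^{-1}\sum_{i\notin T}e_{t,T}(i)^2$. By the fourth moment bound, the sample variance on $S_t\setminus T$ is within $O(n^{-1/2})$ of $\Gamma_T$ in $L^2$. An operator and its adjoint have the same norm, so Lemma \ref{spectral} gives
\[
\Var(\E[\Gamma_T\mid S_t])\le\max_{K\ge1}\gamma_{t,K}(m)\Var(\Gamma_T)=O(m/n).
\]
Hence $\hat R_t-R_t(m)\to0$ in probability.

The leading term of the error is a difference of arm means for the fixed outcomes $\epsilon^*_{ti}$. These have bounded fourth moments, by Jensen's inequality. By Neyman's formula, the variance of this term is at most $\frac n{n-1}\sum_tR_t(m)/n_t$. Pass to a subsequence on which $n$ times the variance converges. If the limit is zero, the coverage tends to one. Otherwise the finite population central limit theorem \cite{LD} applies, because $\max_i(\epsilon_{ti}^*)^2=O(\sqrt n)$.
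\end{proof}

\subsubsection{Proof of Theorem \ref{minimax}(i)}

\begin{proof}
The error $D=\hat\tau_w-\tau$ has mean zero by Lemma \ref{cov}. If $D\neq0$, take $g=D/\|D\|$ and $b_K=\|\Pi_Kg\|^2$. Applying Lemma \ref{cov} to each term gives
\[
\|D\|=\langle D,g\rangle\le\max_b\sum_{t,m}w_{t,m}c_m\sqrt{r_t(m)\Delta_{t,b}(m)} .
\]
The sum is linear in $w$ and concave in $b$. By the minimax theorem, the minimum of the right side over $w$ is $s_n(r)$.
\end{proof}

\subsubsection{Proof of Theorems \ref{minimax}(ii) and \ref{ci}(iii)}

\begin{proof}
\emph{A prior.} Fix $b$. Put $\tilde b_0=n^{-1/2}$ and $\tilde b_K=b_K+n^{-1/2}/\bar k$ for $1\le K\le\bar k$. Let $G$ be a random function on the set of assignments, independent of the actual assignment, with density proportional to $e^{-Q(G)/2}$, where
\[
Q(\varphi)=\sum_{K=0}^{\bar k}\frac{\tilde b_K}{d_K}\|\Pi_K\varphi\|^2 .
\]
Set $\mathbf{x}_i=i$ and $\sigma_t=(1+n^{-1/4})^{-1}\min_mc_m\sqrt{r_t(m)\Delta_{t,b}(m)}$. We may assume $\sigma_1+\sigma_0>0$.

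The \emph{list} of unit $i$ in arm $t$ consists of the values of $G$ at the assignments that do not put $i$ in arm $t$. Let $y_{1i}$ be $\sigma_1$ times the average of its list, and let $y_{0i}$ be $-\sigma_0$ times the average of its list. Then $\tau=(\sigma_1+\sigma_0)\langle1,G\rangle$.

Suppose for now that observing $y_{ti}$ discloses the list. A training set $T$ in arm $t$ then discloses $G$ outside the event $\{T\subset S_t\}$. Let the algorithm return the posterior mean of each $y_{ti}$.

\emph{Posterior variances.} The undisclosed part of $G$ is Gaussian. Its precision is the restriction of $Q$ to functions supported on $\{T\subset S_t\}$. These are functions on the $(n_t-m)$-subsets of $T^c$, where $m=|T|$, and $Q$ is invariant under permutations of $T^c$. So each irreducible component of this smaller space is an eigenspace. If $\varphi$ lies in one component and $\psi\one\{T\subset S_t\}$ is a multiple of $\varphi$, it follows that
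\begin{equation}\label{post}
\Var\big(\langle\psi,G\rangle\mid\text{disclosed values}\big)=\langle\psi,\varphi\rangle^2/Q(\varphi).
\end{equation}

Let $\pi_T=\one\{T\subset S_t\}/\P(T\subset S_t)$. Then $\|\Pi_K\pi_T\|^2$ is the sum of $\E[g\mid T]^2$ over an orthonormal basis of $V_K$. By symmetry it depends on $T$ only through $m$, so Lemma \ref{spectral} shows that it equals $d_K\gamma_{t,K}(m)$. Thus $Q(\pi_T)=\sum_K\tilde b_K\gamma_{t,K}(m)$.

The full data disclose $G$ except at the actual assignment. Take $m=n_t$, $\psi=1$ and $\varphi=\pi_T$ in (\ref{post}). The posterior of $\tau$ is normal with variance
\[
V=(\sigma_1+\sigma_0)^2/(1+2n^{-1/2}).
\]

Next let $m<n_t$ and $i\notin T$. Put $z_i=\one\{i\in S_t\}$ and $\bar z=(n_t-m)/(n-m)$. Take $\varphi=\pi_{T\cup\{i\}}-\pi_T=\pi_T(z_i-\bar z)/\bar z$, which lies in the degree-one component. Since $\pi_T$ is the average of the $\pi_{T\cup\{i\}}$, symmetry gives
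\[
Q(\varphi)=Q(\pi_{T\cup\{i\}})-Q(\pi_T)\ge\Delta_{t,b}(m).
\]
The difference between $y_{ti}$ and the mean of $y_t$ on $T^c$ is $\pm\sigma_t\langle\psi,G\rangle$, where $\psi=\frac n{n-n_t}(\bar z-z_i)$ on $\{T\subset S_t\}$. Here $\langle\psi,\varphi\rangle=-1/c_m$. So (\ref{post}) shows that the prior mean of $R_t(m)$ is at most $r_t(m)/(1+n^{-1/4})^2$.

\emph{The constraint holds with high probability.} For each $T$, the vector $e_{t,T}$ is centered Gaussian and exchangeable, and it sums to zero. So $R_t(m)$ is its prior mean times an average of $\chi^2_d/d$ variables, with $d=n-m-1\ge\bar k$. By Jensen's inequality, the Chernoff bound for one such variable also applies to the average. Hence
\[
R_t(m)\le r_t(m)/(1+n^{-1/4})\quad\text{for all }t,m,
\]
except with prior probability at most $\kappa_n=n\exp(-\bar kn^{-1/2}/8)\to0$.

\emph{Disclosing the lists.} If $\sigma_t=0$, leave $y_t=0$; the other arm still discloses $G$ as above. Otherwise, round $y_{ti}$ down to a multiple of a small $\iota>0$, and add $\iota$ times a Borel injection of its list into $(0,1)$. The new outcome carries exactly the same information as the list. This moves $\tau$ by at most $2\iota$ and $\sqrt{R_t(m)}$ by at most $\iota$. We take $\iota$ so small that $\iota\le\sqrt V/n$ and the last display implies $R_t\le r_t$. Let $\mathcal E$ be the event that $R_t\le r_t$ in both arms.

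\emph{Estimation.} Let $N$ be standard normal. Since the posterior is normal, any estimator satisfies $\P(|\hat\tau-\tau|>x)\ge\P(\sqrt V|N|>x+2\iota)$. Subtracting $\kappa_n$ and integrating gives $\E[(\hat\tau-\tau)^2\one_{\mathcal E}]\ge(1-o(1))V$. The event $\mathcal E$ depends only on the population, so the same bound holds for the worst population in $\mathcal E$. Taking $b$ to attain $s_n(r)$ proves Theorem \ref{minimax}(ii).

\emph{Intervals.} Use the curves $r_t(u_t(m))$ and a fixed, finitely supported $b$. By (\ref{Delta}),
\begin{equation}\label{limit}
\max_m\big|nc_m^2\Delta_{t,b}(m)-\lambda_tq_b(u_t(m))\big|\to0 .
\end{equation}
So $\liminf nV$ can be made arbitrarily close to $s(r)^2$.

The variables $y_{ti}-\bar y_t$ are, up to $\iota$, exchangeable normals that sum to zero and have variance at most $r_t(0)$. Also, $\bar y_t$ has variance $\sigma_t^2\sqrt n\to0$. So with $M=4\max_tr_t(0)^2$, the class $\mathcal P_n$ has prior probability tending to one.

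Let $\Xi(x)=\P(N^2\le x)$, which is concave with $\Xi(0)=0$. The posterior coverage of any interval is at most $\Xi(\hat h^2/V)+o(1)$. By Jensen's inequality,
\[
1-\alpha-o(1)\le\E\,\Xi(\hat h^2\one_{\mathcal P_n}/V)\le\Xi\Big(\sup_{\mathcal P_n}\E[\hat h^2]/V\Big).
\]
This proves Theorem \ref{ci}(iii).
\end{proof}

\subsubsection{Monotonicity and normality}

A \emph{flattening} of a tensor is a matrix obtained by splitting its indices into two nonempty groups. Let $T$ contain each unit independently with probability $\theta\in[c,1-c]$. Write $\chi_j=(\one\{j\in T\}-\theta)/\sqrt{\theta(1-\theta)}$ and $\chi_V=\prod_{j\in V}\chi_j$.

\begin{lemma}\label{flat}
\textup{\textbf{(A concentrated potential gives small flattenings)}}\\
Let $v_T$ be a vector indexed by the units, with Euclidean norm $|v_T|\le C_0$. Suppose that
\[
|v_T-v_{T'}|^2\le\Psi(T')-\Psi(T)\quad\text{whenever }T'\subset T .
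\]
For $k\ge1$, let $A(i,j_1,\dots,j_k)=\E[v_T(i)\chi_{j_1}\cdots\chi_{j_k}]$ for distinct indices, and let $A=0$ otherwise. Then every flattening of $A$ has operator norm at most $C\Var(\Psi)^{1/6}$, where $C$ depends only on $k,c,C_0$.
\end{lemma}

\begin{proof}
Let $\nu=\Var(\Psi)$. We first show that, for every unit vector $x$,
\begin{equation}\label{one}
\Big|\E\Big[v_T\sum_jx_j\chi_j\Big]\Big|\le C\nu^{1/6}.
\end{equation}
By splitting $x$ into positive and negative parts, we may assume $x\ge0$. For $0<h\le\sqrt c$, the product $\Lambda=\prod_j(1+hx_j\chi_j)$ is the likelihood ratio of a random set $T^h$ with larger inclusion probabilities. Couple the two sets so that $T\subset T^h$. Since $\Var\Lambda\le e^{h^2}-1\le4h^2$,
\[
|\E[v_T(\Lambda-1)]|^2=|\E[v_{T^h}-v_T]|^2\le\E[\Psi(T)-\Psi(T^h)]=-\operatorname{Cov}(\Psi,\Lambda)\le2h\sqrt\nu .
\]
Also $\E[(\Lambda-1-h\sum_jx_j\chi_j)^2]\le e^{h^2}-1-h^2\le h^4$. So the left side of (\ref{one}) is at most $(2\sqrt\nu/h)^{1/2}+C_0h$. Take $h=\nu^{1/6}$, or let $h\downarrow0$ if $\nu=0$. If $\nu^{1/6}>\sqrt c$, the trivial bound $C_0$ suffices.

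By symmetry in the $j$'s, it remains to bound
\[
\sum A(i,j_1,\dots,j_k)\,P(i,j_1,\dots,j_a)\,P'(j_{a+1},\dots,j_k)
\]
for $0\le a<k$ and unit tensors $P,P'$. Give each unit an independent uniform color from $\{0,\dots,k\}$. Keep only the terms in which $i$ has color $0$ and each $j_l$ has color $l$. On average, this multiplies the sum by $(k+1)^{-(k+1)}$.

For a fixed coloring, the restricted sum is $\E[\langle v_T,\mathbf p\rangle\sum_{j\text{ of color }k}x_j\chi_j]$. The random vector $\mathbf p$ depends only on the $\chi$'s of colors $1,\dots,a$, and $x$ only on those of colors $a+1,\dots,k-1$. They are independent, and each has mean squared norm at most one. Let $\mathcal F$ be generated by the $\chi$'s of all colors except $k$, and apply (\ref{one}) conditionally on $\mathcal F$. The restricted sum is at most
\[
C\,\E\big[|\mathbf p|\,|x|\Var(\Psi\mid\mathcal F)^{1/6}\big]\le C\big(\E[\Var(\Psi\mid\mathcal F)^{1/3}]\big)^{1/2}\le C\nu^{1/6}.\qedhere
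\]
\end{proof}

The next lemma is a known combination of results; see \cite{NPR}.

\begin{lemma}\label{clt}
Fix $k$. Let the $X_i$ be independent and uniformly bounded, with mean zero and variance one. Let $F=\sum_{K=1}^k\sum f_K(i_1,\dots,i_K)X_{i_1}\cdots X_{i_K}$, where the $f_K$ are symmetric, vanish on diagonals and have bounded Euclidean norms. Suppose that $\max|f_1|\to0$, and that the operator norms of all flattenings of $f_2,\dots,f_k$ tend to zero. Then the bounded-Lipschitz distance between the law of $F$ and $\mathcal N(0,\Var F)$ tends to zero.
\end{lemma}

\begin{proof}
For $K\ge2$, the influence $\sum f_K(i,\cdot)^2$ is the squared norm of a row of a flattening. So all influences tend to zero uniformly, and the invariance principle \cite{MOO} lets us take the $X_i$ Gaussian. Each nontrivial contraction of $f_K$ has the form $BB^\top$ for a flattening $B$, and $\|BB^\top\|_{\rm HS}\le\|B\|_{\rm op}\|B\|_{\rm HS}\to0$. Multiple Wiener integrals of fixed distinct orders, with convergent variances and vanishing contractions, are jointly asymptotically normal \cite{NP,PT}. Apply this along subsequences.
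\end{proof}

\subsubsection{Proof of Theorem \ref{ci}(i) and (ii)}

\begin{proof}
Fix $L$ until Step 7. Constants and error terms may depend on $L$, $p_{\min}$ and $\alpha$, but not on the population or the algorithm. The labels $U_{1i}$ are i.i.d.\ uniform. Line 2 of Algorithm \ref{interval} stops with probability at most $2e^{-2n\delta^2}$, and it then returns an interval of length zero. So we may analyze the procedure as if it never stopped. While treating one pair $(t,u)$, we write $y,m,p,U_i,S',H$ for $y_t^L,m_t(u),p_t,U_{ti},S_t',H_t$. Unless stated otherwise, we condition on the draws of $\theta$.

\medskip\noindent\emph{Step 1: a monotone target.}
If $|T|\ge m$, let $\rho_T$ be the element of $y-\mathcal C_T$ of least norm, and put $\Phi(T)=\|\rho_T\|_n^2\le4L^2$. Otherwise put $\rho_T=0$ and $\Phi(T)=8L^2$. The convex sets $\mathcal C_T$ increase with $T$. So the projection inequality gives $\|\rho_T-\rho_{T'}\|_n^2\le\Phi(T')-\Phi(T)$ for $T'\subset T$. This also holds trivially when $|T'|<m$. With $v_T=\rho_T\one_{T^c}$ and $\Psi(T)=\Phi(T)-4L^2|T|/n$, we obtain
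\begin{equation}\label{mono}
\|v_T-v_{T'}\|_n^2\le\Psi(T')-\Psi(T)\qquad(T'\subset T).
\end{equation}

Let $R^*_{t,u}$ be the minimum of $R_t(m)$ and the population variance of the unclipped $y_t$. Compare $\rho_T$ with the candidates from one uniformly random $T'\subset T$ of size $m$, using either the best shift $a$ or the best constant. Constants in $[-L,L]$ are available as mixtures of the two extreme shifts. Since clipping is a contraction,
\begin{equation}\label{risk}
\E\Phi(T)/(1-\theta)\le R^*_{t,u}+o(1).
\end{equation}

\medskip\noindent\emph{Step 2: the aggregate is close to the target.}
With probability tending to one, $m\le|T|\le m+3\eta n$. On this event, the restriction to $T$ of any vector in $y-\mathcal C_T$ has squared norm $O(\eta)$. For each $T'$, the candidate is piecewise linear in $a$ with at most $2n$ breakpoints. So $\mathcal C_T$ is the hull of $N\le2n\binom{|T|}m$ vectors, and $\log N=O(n\eta\log(1/\eta))=o(n\delta)$.

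Given $T$, the set $H$ contains each unit of $T^c$ independently with probability $\delta/(1-\theta)$. The difference
\[
\frac{1-\theta}{n\delta}\sum_{i\in H}(y_i-g'_i)^2-\frac1n\sum_{i\notin T}(y_i-g'_i)^2
\]
is a quadratic form in $y-g'$. Its supremum over $g'\in\mathcal C_T$, in absolute value, is at most the largest absolute value of the associated bilinear form over the $N^2$ pairs of generators. By Bernstein's inequality, this maximum has mean $O(\sqrt{\log N/(n\delta)})=o(1)$. Hence $\|y-g\|_n^2\le\Phi(T)+o_p(1)$. The projection inequality and boundedness now give
\[
\E\|y-g-\rho_T\|_n^2=o(1).
\]

\medskip\noindent\emph{Step 3: reduction to a polynomial.}
We have $\sqrt n(\tilde Y-\bar y)=n^{-1/2}\sum_i\omega'(U_i)(y_i-g_i)$, where $\omega'$ is $0$ on $T\cup H$, is $1/\zeta-1$ on $S'\setminus T$, and is $-1$ elsewhere. Define
\[
\omega(U)=\one\{U>\theta\}\Big(\frac{1-\theta}{p-\theta}\one\{U\le p\}-1\Big),\qquad\xi=n^{-1/2}\sum_i\omega(U_i)\rho_T(i).
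\]
Given $(T,H)$, the $\omega'(U_i)$ are independent, centered and bounded. Given $T$, the $\omega'(U_i)-\omega(U_i)$ are independent and centered, with variance $O(\delta)$. So Step 2 gives $\sqrt n(\tilde Y-\bar y)-\xi\to0$ in $L^2$. The same conditioning gives $\tilde R-\Phi/(1-\theta)\to0$ in $L^2$.

Expanding $\rho_{T\setminus\{i\}}(i)$ in the basis $\chi_V$, we get
\[
\xi=n^{-1/2}\sum_i\sum_{V\not\ni i}a_i(V)\,\omega(U_i)\chi_V,\qquad a_i(V)=\frac{\E[v_T(i)\chi_V]}{1-\theta},\qquad\frac1n\sum_{i,V}a_i(V)^2\le C.
\]
Let $X_i$ be the standardized version of $\one\{U_i\le p\}$. The vectors $X$ for the two arms differ only in sign. Direct calculation gives
\[
\E[\omega(U_i)\mid X]=\sqrt{\lambda_t}\,X_i,\qquad\E[\chi_j\mid X]=\sqrt\kappa\,X_j,\qquad\kappa=\frac{\lambda_t\theta}{1-\theta}=u+o(1).
\]

Conditioning on $(S',H)$ also acts on each factor separately. It gives factors within $o(1)$ of these in $L^2$. For $\chi_j$, both versions have norm at most some constant $\varrho<1$. By telescoping, the two conditional expectations of $\omega(U_i)\chi_V$ differ in $L^2$ by at most $o(1)(|V|+1)\varrho^{|V|-1}$. Terms with different sets $V\cup\{i\}$ are orthogonal, and each such set arises from $|V|+1$ terms. Therefore $\E[\xi\mid S',H]-\E[\xi\mid X]\to0$ in $L^2$. The same argument applies to $\Phi$. Up to errors that vanish in $L^2$, we conclude that $\hat R_{t,u}=\E[\Phi\mid X]/(1-\theta)$, and that $\sqrt n(\hat Y_{t,u}-\bar y)$ equals
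\[
F_{t,u}=\sqrt{\lambda_t/n}\,\sum_i\sum_{V\not\ni i}\kappa^{|V|/2}a_i(V)X_iX_V .
\]

\medskip\noindent\emph{Step 4: the potential depends on few units.}
This is the argument of Friedgut \cite{Friedgut}. Let $D_j=\Psi(T\setminus\{j\})-\Psi(T\cup\{j\})$, which lies in $[0,C]$ by (\ref{mono}). Put $\Inf_j=\E D_j$ and $\Inf=\sum_j\Inf_j$. Then $\Inf=-\frac{d}{d\theta}\E\Psi$, so its average over the draw of $\theta$ is at most $C/\eta$. With probability tending to one, all the draws therefore satisfy $\Inf\le(\log n)^{3/4}$. Assume that they do.

Let $J$ be the set of units with $\Inf_j>n^{-1/4}$ for some $(t,u)$. Then $|J|=o(\sqrt n)$. By hypercontractivity \cite[Chapter 10]{OD}, the part of degree at most $k$ of any function $\varphi$ of $T$ has $L^2$ norm at most $C_1^k\|\varphi\|_{4/3}$, for a constant $C_1>1$. Let $\hat\Psi(V)=\E[\Psi\chi_V]$. We have $\sum_V|V|\hat\Psi(V)^2\le C\,\Inf$ and $\|D_j\|_{4/3}^2\le C\,\Inf_j^{3/2}$. Splitting at degree $k$ gives
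\[
\E\Var(\Psi\mid T\cap J)=\sum_{V\not\subset J}\hat\Psi(V)^2\le\frac{C\,\Inf}k+CC_1^{2k}n^{-1/8}\,\Inf .
\]
With $k=\lfloor\log n/(32\log C_1)\rfloor$, this is $o(1)$. The same holds for $\Phi$, since $\Var(|T|/n)\to0$. Write $X_J=(X_j)_{j\in J}$. It follows that $\hat R_{t,u}$ is within $o(1)$ in $L^2$ of
\[
R^J_{t,u}=\E[\Phi\mid X_J]/(1-\theta).
\]

Let $w^J$ and $\sigma^J$ be defined like $\hat w$ and $\hat\sigma$, with $R^J$ in place of $\hat R$. The objective is continuous, and it is strictly convex in $w$. So its minimizer is uniformly continuous in $(R,\lambda_1)$ on compact sets. Hence $\hat w-w^J\to0$ and $\hat\sigma-\sigma^J\to0$ in probability. Taking $b_1=1$ shows that $\sigma^J\ge2L^{-1/2}$.

\medskip\noindent\emph{Step 5: conditional normality.}
The terms of $F_{t,u}$ with $i\in J$ sum to $n^{-1/2}\sum_{i\in J}\E[\omega(U_i)\rho_T(i)\mid X]=O(|J|/\sqrt n)$, so we discard them. Given $X_J$, what remains has the same form as $F_{t,u}$, with $i$ and $V$ outside $J$ and with coefficients
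\[
\bar a_i(V)=\E[v_T(i)\chi_V\mid X_J]/(1-\theta).
\]
Let $\alpha_K=\frac1n\sum_i\sum_{|V|=K-1}\bar a_i(V)^2$. By Parseval's identity and Jensen's inequality, $\sum_K\alpha_K\le R^J_{t,u}$. By Cauchy-Schwarz, the part of degree $K$ has conditional variance at most $\lambda_tK\kappa^{K-1}\alpha_K$.

Put $F=\sum_u(w^J_{1,u}F_{1,u}-w^J_{0,u}F_{0,u})$, and let $b_K$ be the fraction of its conditional variance in degree $K$. Take the conditional covariance of each term with $F/\Var(F\mid X_J)^{1/2}$, and apply Cauchy-Schwarz over $K$. This gives
\[
\Var(F\mid X_J)^{1/2}\le\sum_{t,u}w^J_{t,u}\sqrt{\lambda_tR^J_{t,u}\,q_b(\kappa)}\le\sigma^J+o(1).
\]
Here we used that $\sup_KK|\kappa^{K-1}-u^{K-1}|\to0$.

The degrees above $k$ contribute variance at most $C\sum_{t,u}\sup_{K>k}K\kappa^{K-1}$, which is uniformly small for large $k$. In degree one, the coefficients are $O(n^{-1/2})$. In each degree from $2$ to $k$, the kernel of $F$ is a bounded linear combination of symmetrized tensors $n^{-1/2}\bar a_i(V)$. Each such tensor is an average, over $T\cap J$ given $X_J$, of the tensors with $T\cap J$ fixed. By (\ref{mono}), Lemma \ref{flat} applies to the latter, with $v_T/\sqrt n$ restricted to $J^c$. So all flattenings have operator norm at most
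\[
C\sum_{t,u}\E\big[\Var(\Psi\mid T\cap J)^{1/6}\mid X_J\big]=o_p(1).
\]
By Lemma \ref{clt}, the conditional law of $F$ is within $o_p(1)$ of a centered normal law with standard deviation at most $\sigma^J+o(1)$.

Let $\tau^L$ be the average effect for the clipped outcomes, and let $\hat\tau^L=\sum_u(\hat w_{1,u}\hat Y_{1,u}-\hat w_{0,u}\hat Y_{0,u})$. We have shown that $\sqrt n(\hat\tau^L-\tau^L)=F+o_p(1)$. Since $\sigma^J\ge2L^{-1/2}$, we get, now averaging over the draws of $\theta$ as well,
\begin{equation}\label{cover}
\P\big(\sqrt n\,|\hat\tau^L-\tau^L|\le z_{1-\alpha/2}\hat\sigma-L^{-3/4}\big)\ge1-\alpha-L^{-1/4}-o(1).
\end{equation}

\medskip\noindent\emph{Step 6: length.}
The sum defining $\sigma(w,R)$ is jointly concave in $(b,R)$, so $\sigma(w,\cdot)$ is concave. Its square is therefore quasiconcave. It is also positive and homogeneous of degree one on positive arrays, and hence concave. For every fixed $w$, we have $\hat\sigma\le\sigma(w,\hat R+1/L)+2/L$. By Jensen's inequality, Step 3 and (\ref{risk}),
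\begin{equation}\label{length}
(\E\hat\sigma^2)^{1/2}\le\min_w\sigma(w,R^*+1/L)+2/L+o(1).
\end{equation}

\medskip\noindent\emph{Step 7: letting $L$ grow.}
For fixed $L$, the $o(1)$ terms in (\ref{cover}) and (\ref{length}) vanish along every sequence of populations and algorithms, and hence uniformly. So they still vanish along some sequence $L_n\to\infty$.

If the fourth moments are at most $M$, then $\|y_t-y_t^L\|_n^2\le M/L^2$. By Chebyshev's inequality, $\sqrt n$ times the error of the difference of means for $y-y^L$ exceeds $L^{-3/4}$ in absolute value with probability at most $C'ML^{-1/2}$. Here $C'$ depends only on $p_{\min}$. Together with (\ref{cover}), this proves (i).

For (ii), fix $L_0$ and restrict $w$ in (\ref{length}) to $\mathcal U_{L_0}\subset\mathcal U_{L_n}$. The minimax theorem gives
\[
\limsup_n(\E\hat\sigma^2)^{1/2}\le\sup_b\sum_t\min_{u\in\mathcal U_{L_0}}\sqrt{\lambda_tr_t(u)q_b(u)} .
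\]
Let $h=2^{-L_0}$. Every $u\ge h$ has a grid point $u'\in[u-h,u]$, and $q_b(u')\le q_b(u)$. For $u<h$, we have $q_b(h)\le q_b(u)+2h$. The curves $r_t$ are uniformly continuous and bounded away from zero. So the right side tends to $s(r)$ as $L_0\to\infty$.
\end{proof}

\end{document}
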